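\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Divisors of small degree on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{xthm}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\QQbar}{\overline{\mathbf{Q}}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}
\maketitle

\begin{abstract}
\noindent
On a congruence cover of degree $I$ of a fixed Shimura surface, or of a fixed
simple Shimura variety of Hodge type of higher dimension, every prime divisor
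that is not totally geodesic has degree at least $I/(\log I)^{O(1)}$. The power
of $I$ is optimal. For ball quotients and the other Shimura surfaces, this gives
nearly sharp bounds for the genus and the monodromy of curves.
\end{abstract}

\section*{\large Introduction}

Let $(G,\mathcal X)$ be a Shimura datum of Hodge type whose derived group $H$ is
simply connected. Let $\DD$ be a component of $\mathcal X$ and let $n$ be its
dimension. We assume either that $n=2$, or that $n>2$ and $H$ is almost simple
over $\QQ$. Arithmetic ball quotients, Hilbert and quaternionic modular
varieties, and products of two modular or Shimura curves all arise from such
data.

Fix a faithful representation of $H$, so that $H(\ZZ)$ is defined. For a
congruence subgroup $\Gamma\subset H(\ZZ)$ put $S_\Gamma=\Gamma\backslash\DD$.
Let $\omega$ be the invariant K\"ahler form on $\DD$ that represents the
canonical class. When $\Gamma$ is torsion free, the {\it relative degree} of a
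reduced divisor $Z$ on $S_\Gamma$ is
$$
\delta(Z)=\int_Z\omega^{n-1}\Big/\int_{S_\Gamma}\omega^{n}.
$$
In general, $\delta(Z)$ is the relative degree of the reduced inverse image of
$Z$ in any torsion free cover. Our result is as follows.

\begin{xthm}
There are constants $c,\kappa>0$, independent of $\Gamma$, with the following
property. Suppose that $\Gamma$ has index $I$ in $H(\ZZ)$ and that its level has
$s$ distinct prime factors. Then every prime divisor $Z$ on $S_\Gamma$ that is
not totally geodesic satisfies
$$
\delta(Z)\ge\frac{c}{(1+s)^{\kappa}}\qquad\hbox{and}\qquad
\delta(Z)\ge\frac{c}{(\log 2I)^{\kappa}}\,.
$$
\end{xthm}

The inverse images of a fixed divisor have bounded relative degree. So the
theorem is optimal when $s$ is bounded, and optimal up to the logarithm in
general. We do not know how to remove the logarithm, and we prove nothing in
higher codimension.

The question goes back to automorphisms of modular curves. Dose, Fern\'andez,
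Gonz\'alez and Schoof~\cite{DFGS} found an exotic involution of $X_{ns}(11)$ and
suggested that $X_{ns}(p)$ has none when $p$ is large. This was proved by Dose,
Lido and Mercuri~\cite{DLM1}, who later treated other curves of large prime
level~\cite{DLM2}. An automorphism of a modular curve $X$ is modular exactly
when its graph in $X\times X$ is totally geodesic. Graphs have the smallest
degree that a correspondence can have. The theorem shows that exotic
correspondences do not appear until the degree is almost as large as the genus,
and that the same holds for divisors in higher dimension.

The general lower bounds for degrees known to us rest on the injectivity radius.
They are due to Hwang and To~\cite{HT}, and were developed by Bakker and
Tsimerman~\cite{BT1,BT2} to prove geometric forms of the Frey--Mazur and torsion
conjectures. On a ball quotient, the volume of a divisor inside one embedded
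ball cannot account for a degree larger than $I^{1-1/n}$. Ball quotients are the
main case of the theorem. They do not have property~(T), and they need not have
cusps or totally geodesic divisors.

The idea is that the Eichler--Shimura relation turns any divisor into a
principal one of comparable degree. A principal divisor of small degree is zero,
and the resulting identity between Hecke translates forces the original divisor
to be totally geodesic. For automorphisms of curves, the use of the
Eichler--Shimura relation together with a gonality bound goes back to Kenku and
Momose~\cite{KM}; see also~\cite{DLM1}. The bound for principal divisors is the
argument of Li and Yau~\cite{LY,BLY}, which Abramovich~\cite{ABR} applied to
modular curves. Recognizing special subvarieties from their $\ell$-adic
monodromy and their Hecke translates is an idea of Edixhoven and
Yafaev~\cite{EY}.

Principal divisors are treated in section~\ref{deg}. In section~\ref{rel} we
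construct operators that annihilate the Picard group, and in section~\ref{mon}
we show that they act injectively on divisors with large monodromy.
Section~\ref{div} contains the proof of the theorem and its consequences for
curves on Shimura surfaces.

\section{\large Degrees}\label{deg}

We begin by fixing notation. We then bound the degree of a principal divisor
from below.

The theorem involves only $H$ and $\DD$, and we distinguish two cases. In
{\it case}~A the group $H$ is of Dynkin type~A. This includes the products of
two curves. Here we may and do take $(G,\mathcal X)$ to be a unitary datum of
PEL type; for quaternionic groups see~\cite{DEL}, Section~6. Otherwise we are in
{\it case}~T. Then every non-compact simple factor of $H(\RR)$ has rank at least
$2$, so that $H(\RR)$ has Kazhdan's property~(T).

Choose an integral structure on $G$ and a finite set of primes $\Sigma$,
containing $2$ and $3$, such that for $p\notin\Sigma$ the following hold. The
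group $G(\ZZ_p)$ is hyperspecial and meets $H(\QQ_p)$ in $H(\ZZ_p)$. The latter
is topologically perfect and is a product over the $\QQ$-simple factors of $H$.
In case~A the PEL datum is unramified at $p$ and $G(\ZZ_p)$ is the stabilizer of
a self-dual lattice. A prime $\ell\notin\Sigma$ is called {\it good} if $G$
splits over $\QQ_\ell$. The good primes have positive density.

We work with neat compact open subgroups $K=\prod K_p$ of $G(\Af)$ for which
$K\cap H(\Af)$ is a product over the $\QQ$-simple factors of $H$. If $\Gamma$
has level $N$, there is such a $K$ with
\begin{equation}\label{level}
H(\QQ)\cap K\subset\Gamma,\qquad
K_p=G(\ZZ_p)\ \hbox{ for all $p\notin\Sigma$ with $p\nmid N$}.
\end{equation}
Indeed, at each remaining prime take $K_p=UU'$. Here $U$ is a small open product
subgroup of $H(\QQ_p)$, and $U'$ is a small open subgroup of $G(\QQ_p)$ that
normalizes $U$ and satisfies $U'\cap H(\QQ_p)\subset U$.

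Let $S$ be the Shimura variety of level $K$, over the reflex field $E$. The
components of $S(\CC)$ are the quotients of $\DD$ by congruence groups
$H(\QQ)\cap aKa^{-1}$ with $a\in G(\Af)$. They all have the same volume
$v=\int\omega^n$. The canonical bundle of $S$ extends to an ample $\QQ$-line
bundle $L$ on the Baily--Borel compactification $S^*$. The boundary of $S^*$ has
codimension at least $2$, unless $H$ has a factor ${\rm SL}_2$ over $\QQ$. In
that event the components of $S^*$ are products of two smooth curves, and we put
$S^\circ=S^*$. Otherwise we put $S^\circ=S$. Thus $S^\circ$ is smooth and its
complement in $S^*$ has codimension at least~$2$.

We identify a divisor on $S$ with its closure in $S^\circ$. We call it
{\it principal}, or {\it torsion}, if its class in $\Pic(S^\circ_\CC)$ is zero,
or has finite order. For a prime divisor $Z$, the number
$\deg Z=\int_Z\omega^{n-1}$ equals the degree of the closure of $Z$ in $S^*$
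with respect to $L$; see~\cite{MUM}. For $D=\sum m_ZZ$ we put
$$
\|D\|=\frac1v\sum|m_Z|\deg Z.
$$
This norm is invariant under $\Aut(\CC/E)$.

\begin{prop}\label{gap}
There is a constant $c_1>0$, independent of $K$, such that every non-zero
principal divisor $D$ on $S_\CC$ satisfies $\|D\|\ge c_1$. In case~{\rm T} the
same holds for non-zero torsion divisors.
\end{prop}

\noindent{\bf Proof.}\, Let $S_1$ be a component on which $D$ is not zero. On it
we have $D={\rm div}(f)$ for a non-constant rational function $f$. For almost
all $z\in\PP^1(\CC)$, the fiber $f^{-1}(z)$ is linearly equivalent on $S^*$ to
the divisor of zeroes of $f$. Its degree is therefore at most $v\|D\|$.

Identify $\PP^1(\CC)$ with the unit sphere in $\RR^3$, with area form $\alpha$.
The direct image under $f$ of the measure $\omega^n$ has no atoms. By Hersch's
lemma~\cite{LY}, after composing $f$ with a M\"obius transformation, its three
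coordinates $u_1,u_2,u_3$ have mean zero on $S_1$. They satisfy $\sum u_i^2=1$.
Since $f$ is holomorphic outside a subvariety of codimension $2$, we have
$$
\sum_i\int_{S_1}|\nabla u_i|^2\,\omega^n
=2n\int_{S_1}f^*\alpha\wedge\omega^{n-1}
=2n\int_{\PP^1}\deg f^{-1}(z)\;\alpha(z)\le 8\pi n\,v\|D\|.
$$
In particular, the $u_i$ lie in the Sobolev space $W^{1,2}(S_1)$. Let $\lambda$
be the bottom of the spectrum of the Laplacian on functions of mean zero. Then
the left hand side is at least $\lambda v$, and so $\|D\|\ge\lambda/8\pi n$. By
Clozel's theorem~\cite{CLO}, there is a positive lower bound for $\lambda$ that
is valid for all congruence subgroups of $H(\QQ)$.

In case~T, suppose that $mD={\rm div}(f)$. An $m$-th root of $f$ defines a
finite \'etale cover of $S_1$. On a component of this cover, the inverse image
of $D$ is principal and has the same relative degree. The cover need not be of
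congruence type, but property~(T) bounds $\lambda$ from below for all lattices
in $H(\RR)$. So the same argument applies.\hfill$\square$

\section{\large Relations}\label{rel}

Here we construct operators of controlled norm that send every divisor to a
principal one. Throughout, $\ell$ is a good prime with $K_\ell=G(\ZZ_\ell)$.

Let $\HH$ be the commutative ring of compactly supported, $\ZZ$-valued,
$K_\ell$-bi-invariant functions on $G(\QQ_\ell)$. For $h\in\HH$, let $\|h\|$ be
the sum of $|h|$ over $G(\QQ_\ell)/K_\ell$. The Hecke correspondences are
defined over $E$. They are finite \'etale over $S$ and finite flat over
$S^\circ$. So $\HH$ acts on divisors, on $\Pic(S^\circ)$ and on cohomology, and
it commutes with $\Aut(\CC/E)$. We have $\|hD\|\le\|h\|\,\|D\|$.

Let $X_*$ be the cocharacter lattice of a split maximal torus of $G_{\QQ_\ell}$.
The Satake transform $h\mapsto\widehat h$ identifies $\HH\otimes\CC$ with the
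Weyl invariants in the group ring $\CC[X_*]$, whose basis we write as $e^\nu$.
Let $\Omega\subset X_*$ be the Weyl orbit of the Hodge cocharacter, or of its
inverse. The sign depends on conventions and plays no role below. No element of
$\Omega$ is central. The {\it Hecke polynomial} $P(t)$ is defined by
$$
\widehat P(t)=\ell^{\,b}\prod_{\nu\in\Omega}\big(t-\ell^{\,n/2}e^\nu\big).
$$
In the basis of double cosets, the coefficients of $P$ are given by integral
Laurent polynomials in $\ell$ that depend only on the root datum, on $\Omega$
and on~$b$; see~\cite{GRO}. We fix the integer $b$, independently of $\ell$, so
that $P\in\HH[t]$. The coefficients of $P$ then have norm $\ell^{O(1)}$. Here
and below, implied constants are independent of $\ell$ and $K$.

Let $\sigma\in{\rm Gal}(\QQbar/E)$ be a geometric Frobenius element at a place
above $\ell$. As $G$ splits over $\QQ_\ell$, the residue field of $E$ at this
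place is $\FF_\ell$.

\begin{prop}\label{congruence}
The operator $P(\sigma)$ annihilates
\begin{itemize}
\item[\rm(a)] the groups $H^i(S_{\QQbar},\QQ_p)$, for all $i$ and all primes
$p\ne\ell$;
\item[\rm(b)] in case~{\rm A}, the groups $H^1(S_{\QQbar},\ZZ/m\ZZ)$, for all
$m$ prime to $\ell$.
\end{itemize}
\end{prop}

\noindent{\bf Proof.}\, Part (a) is the Eichler--Shimura relation conjectured by
Blasius and Rogawski~\cite{BR}. For data of Hodge type it was proved by
Wu~\cite{WU}. By Poincar\'e duality, the statements with and without compact
supports are equivalent.

For (b) we use two theorems of Wedhorn on PEL data with $G$ split at $\ell$. The
ordinary locus is dense in the reduction modulo $\ell$~\cite{WED1}, and the
Frobenius correspondence is a root of $P$ in the $\QQ$-algebra of cycles on the
space of $\ell$-power isogenies~\cite{WED2}.

Put $k=\overline{\FF}_\ell$ and let $\mathcal S$ be the smooth model of $S$ over
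the Witt vectors of $k$. Let $\mathcal U\subset\mathcal S$ be the complement of
the non-ordinary locus of $\mathcal S_k$. That locus has codimension at least
$2$ in $\mathcal S$. By~\cite{LAN}, the model $\mathcal S$ has a smooth
compactification whose boundary is a relative normal crossings divisor. So, with
coefficients in $\ZZ/m\ZZ$, base change and purity give
$$
H^1(S_{\QQbar})=H^1(\mathcal U)=H^1(\mathcal S)=H^1(\mathcal S_k)
\subset H^1(\mathcal U_k).
$$
An ordinary abelian variety over an algebraically closed field has only finitely
many subgroup schemes of a given order. Hence the Hecke correspondences extend
to finite correspondences on $\mathcal U$. These act on \'etale cohomology,
compatibly with restriction to both fibers. The group of finite correspondences
on $\mathcal U_k$ is torsion free, so Wedhorn's relation holds in it with
integral coefficients. Thus $P(\sigma)$ vanishes on $H^1(\mathcal U_k)$, and (b)
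follows.\hfill$\square$

\medskip

We now introduce three operators:
$$
Q=P(\ell\sigma),\qquad
R_j={\rm Res}_t\big(P(t),P(\ell^{\,n-j}t)\big)\in\HH\quad\hbox{for $j=0,1$.}
$$
The first acts on divisors over $\QQbar$, and the two resultants act on divisors
over $\CC$. Each multiplies the norm of a divisor by at most $\ell^{O(1)}$.

\begin{prop}\label{kill}
The following hold.
\begin{itemize}
\item[\rm(a)] For every divisor $D$ on $S_{\QQbar}$, the divisor $R_1R_0QD$ is
torsion.
\item[\rm(b)] In case~{\rm A}, the operator $Q$ annihilates all elements of
$\Pic(S^\circ_{\QQbar})$ of finite order prime to $\ell$.
\item[\rm(c)] For every divisor $D$ on $S_\CC$ and every
$\tau\in\Aut(\CC/\QQbar)$, the divisor $R_1(D-\tau D)$ is principal.
\end{itemize}
\end{prop}

\noindent{\bf Proof.}\, Let $\overline S\to S^*$ be a resolution of
singularities over $E$ that is an isomorphism above $S^\circ$. Fix a prime
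$p\ne\ell$. For $j=0,1$, the group $V_j=H^j(\overline S_{\QQbar},\QQ_p)$ is a
subspace of $H^j(S_{\QQbar},\QQ_p)$. Each Hecke correspondence has a smooth
compactification on which both projections extend to morphisms to $\overline S$.
It follows that $\HH$ preserves $V_j$. It also acts on the abelian variety
$B=\Pic^0(\overline S_{\QQbar})$, compatibly with the restriction map from $B$
to $\Pic(S^\circ)$.

We first show that $R_j$ annihilates $V_j$. Consider the Galois equivariant
pairing
$$
V_j\times V_j\longrightarrow\QQ_p(-j),\qquad
(x,y)\longmapsto x\cdot y\cdot L^{n-j}.
$$
It is non-degenerate. This is clear for $j=0$. For $j=1$ it follows from the
inequality $i\,x\cdot\overline x\cdot L^{n-1}>0$, which holds for non-zero
holomorphic $1$-forms $x$. The adjoint of $\sigma$ is $\ell^{\,j}\sigma^{-1}$.
The two pull-backs of $L$ to a Hecke correspondence agree. So the adjoint of
$h\in\HH$ is its transpose, whose Satake transform is obtained by replacing each
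$e^\nu$ by $e^{-\nu}$. We take the adjoint of the relation $P(\sigma)=0$ and use
the identity
$$
\ell^{\,j}t^{-1}-\ell^{\,n/2}e^{-\nu}
=-\ell^{\,j-n/2}\,t^{-1}e^{-\nu}\big(\ell^{\,n-j}t-\ell^{\,n/2}e^{\nu}\big).
$$
This shows that $P(\ell^{\,n-j}\sigma)$ vanishes on $V_j$ as well. The resultant
$R_j$ lies in the ideal of $\HH[t]$ generated by $P(t)$ and $P(\ell^{\,n-j}t)$,
so $R_jV_j=0$. In particular, the endomorphism $R_1$ of $B$ is zero on a Tate
module, and hence is zero.

Part (c) follows, because $\tau$ acts trivially on the N\'eron--Severi group of
$\overline S$, so that the class of $D-\tau D$ comes from $B(\CC)$.

We turn to (a). Twisting Proposition~\ref{congruence}(a), we see that $Q$
annihilates $H^2(S_{\QQbar},\QQ_p(1))$. So the rational cohomology class of $QD$
on $S^\circ$ is a combination of components of $S^\circ\smallsetminus S$. If
there are any such components, they are fibers in a product of two curves. Their
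classes lie in $V_0\eta_1+V_0\eta_2$, where $\eta_i$ is the logarithmic
canonical class of the $i$-th factor. For $h\in\HH$ and $x\in V_0$ we have
$h(x\eta_i)=h(x)\eta_i$, so $R_0$ annihilates these classes. In all cases,
therefore, $R_0QD$ is trivial in $H^2(S^\circ(\CC),\QQ)$.

The kernel of restriction from $H^2(\overline S(\CC),\QQ)$ to
$H^2(S^\circ(\CC),\QQ)$ is spanned by boundary divisors. Hence a multiple of the
class of $R_0QD$ in $\Pic(S^\circ)$ comes from $B$. Since $B$ is divisible, the
class itself is the sum of an element coming from $B$ and a torsion element.
Applying $R_1$ gives~(a).

Finally, the $m$-torsion of $\Pic(S^\circ_{\QQbar})$ is a quotient of
$H^1(S^\circ_{\QQbar},\mu_m)$, which embeds in $H^1(S_{\QQbar},\mu_m)$. Both
maps commute with $\HH$ and $\sigma$. So (b) follows by twisting
Proposition~\ref{congruence}(b).\hfill$\square$

\section{\large Monodromy}\label{mon}

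Our next task is to show that the operators of section~\ref{rel} are injective
on divisors with large monodromy. We keep the same notation.

The {\it monodromy group} of a prime divisor $Z$ on $S_\CC$ is the image in
$H(\QQ)$ of the fundamental group of its smooth locus. We call $Z$
{\it generic} if this group is Zariski dense in $H$.

\begin{prop}\label{generic}
A prime divisor that is not totally geodesic is generic. The closure in
$H(\QQ_\ell)$ of the monodromy group of a generic divisor is open. The group
spanned by the generic divisors is stable under Hecke operators and under
$\Aut(\CC/E)$.
\end{prop}

\noindent{\bf Proof.}\, Suppose that $Z$ is not totally geodesic. Then it is not
a special subvariety. Being a divisor, it is Hodge generic. By Andr\'e's
theorem~\cite{AND}, see also~\cite{MOO}, the identity component of the Zariski
closure of its monodromy group is normal in $H$. If this subgroup omitted a
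$\QQ$-simple factor, the projection of $Z$ to the corresponding factor of $S$
would have finite monodromy. Since $\DD$ is a bounded domain, this projection
would be constant. Then $Z$ would be a point, or a fiber in a product of two
curves. Both are excluded, so $Z$ is generic.

Now let $Z$ be generic. The closure of its monodromy group is a compact
$\ell$-adic Lie group. By Zariski density, its Lie algebra is an ideal in that
of $H_{\QQ_\ell}$. The image of the monodromy group in the corresponding
quotient of $H_{\QQ_\ell}$ is finite and Zariski dense. So the quotient is
trivial and the closure is open. Conversely, a group with open closure is
Zariski dense.

This closure is the image of the \'etale fundamental group in the Galois group
$K_\ell$ of the tower of levels at $\ell$. The tower is defined over $E$, so
$\Aut(\CC/E)$ preserves generic divisors. A Hecke correspondence changes
monodromy groups only by conjugation and commensurability, so it preserves them
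too.\hfill$\square$

\medskip

Write $K=K_\ell K^\ell$, and let $\widetilde S$ be the limit over $\CC$ of the
tower of levels at $\ell$. Its set of complex points is
$G(\QQ)\backslash\mathcal X\times G(\Af)/K^\ell$, and $G(\QQ_\ell)$ acts on it
from the right. Let $A$ be the group of $\QQ_\ell$-points of the connected
center of $G$.

\begin{prop}\label{stabilizer}
Let $Z$ be a generic divisor and let $\widetilde Z$ be an irreducible component
of its inverse image in $\widetilde S$. Then the stabilizer $\Lambda$ of
$\widetilde Z$ in $G(\QQ_\ell)$ is bounded modulo $A$.
\end{prop}

\noindent{\bf Proof.}\, Write $H(\QQ_\ell)=\prod_wH_w$ as a product of split,
simply connected, almost simple groups. By Proposition~\ref{generic}, each
$\Lambda_w=\Lambda\cap H_w$ is open in $H_w$. By a theorem of Tits~\cite{PRA},
it is either compact or equal to $H_w$. Put $\Lambda_0=\prod_w\Lambda_w$.

Suppose that $\Lambda_w=H_w$ for some $w$. Let $H'$ be the $\QQ$-simple factor
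of $H$ to which $H_w$ belongs, and let $[x,a]$ be a point of $\widetilde Z$. For
every $\gamma\in H'(\QQ)$ with $a^{-1}\gamma a\in\Lambda_0K^\ell$, the point
$$
[\gamma^{-1}x,\,a]=[x,\,a\cdot a^{-1}\gamma a]
$$
lies on $\widetilde Z$. By strong approximation with respect to the place $w$,
these elements $\gamma$ are dense in $H'(\RR)$. So $Z$ contains the image of the
orbit $H'(\RR)x$. If $H'=H$, this is impossible because $Z$ is a divisor. If
$H'\ne H$, it makes $Z$ a fiber in a product of two curves, and a fiber is not
generic.

Therefore $\Lambda_0$ is a compact open subgroup of $H(\QQ_\ell)$. It is
normalized by $\Lambda$. So the adjoint action of $\Lambda$ preserves
$\log\Lambda_0$, which is a compact neighborhood of $0$ in the Lie algebra.
Hence $\Lambda$ has bounded image in the adjoint group.\hfill$\square$

\medskip

Let $M$ be the complex vector space with the generic prime divisors as a basis.

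\begin{prop}\label{injective}
The operators $R_0$ and $R_1$ are injective on $M$. The operator $Q$ is
injective on the subspace spanned by the generic divisors defined over $\QQbar$.
\end{prop}

\noindent{\bf Proof.}\, We view Satake transforms as functions on the compact
torus $T={\rm Hom}(X_*,{\rm U}(1))$. The characters that are trivial on all
central cocharacters form a connected subtorus $T_0$. We claim that
$h\in\HH\otimes\CC$ is injective on $M$ whenever $\widehat h$ does not vanish
identically on any coset of $T_0$.

Suppose that $hD=0$ with $D\ne0$. The group $A$ commutes with $h$ and acts on
$S$ through a finite quotient. So we may assume that $A$ acts on $D$ through a
character $\chi$ of finite order. Let $Z$ be a component of $D$, and choose
$\widetilde Z$ and $\Lambda$ as in Proposition~\ref{stabilizer}. For
$g\in G(\QQ_\ell)$, let $\varphi(g)$ be the coefficient in $D$ of the image of
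$\widetilde Zg$ in $S$. Then $\varphi$ is a non-zero function on
$G(\QQ_\ell)/K_\ell$ with central character $\chi$. Since the Hecke
correspondences are \'etale, the equation $hD=0$ gives
$$
\sum_{x\in G(\QQ_\ell)/K_\ell}h(x)\,\varphi(gx)=0\qquad\hbox{for all $g$.}
$$
The group $K_\ell$ permutes transitively the components lying above a given
prime divisor of $S$. So $\varphi$ is supported on finitely many double cosets
$\Lambda gK_\ell$. By Proposition~\ref{stabilizer} it has compact support modulo
$A$. In particular, it lies in $L^2(G(\QQ_\ell)/K_\ell,\chi)$.

By Macdonald's Plancherel formula~\cite{MAC}, the spectral measure of $\HH$ on
this space is absolutely continuous with respect to Haar measure on the coset of
$T_0$ determined by $\chi$. On that coset, the zeroes of the analytic function
$\widehat h$ have measure zero. So $\varphi=0$. This contradiction proves the
claim.

Up to a non-zero constant, $\widehat R_j$ is the product of the factors
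$\ell^{\,n-j}e^\nu-e^{\nu'}$ for $\nu,\nu'\in\Omega$. Since $n-j\ge1$, it has no
zeroes on $T$. Thus $R_0$ and $R_1$ are injective.

The element $\sigma$ commutes with $Q$ and has finite orbits on divisors over
$\QQbar$. If the kernel of $Q$ were not zero, it would contain an eigenvector of
$\sigma$, with a root of unity $\zeta$ as its eigenvalue. This vector would be
annihilated by $P(\ell\zeta)\in\HH\otimes\CC$. The Satake transform of this
operator is $\ell^{\,b}\prod_\nu(\ell\zeta-\ell^{\,n/2}e^\nu)$. No
$\nu\in\Omega$ is central, so no $e^\nu$ is constant on a coset of $T_0$. The
claim applies, and $Q$ is injective.\hfill$\square$

\section{\large Divisors}\label{div}

We can now prove the theorem. Let $N$ be the level of $\Gamma$, that is, the
least integer for which $\Gamma$ contains the principal congruence subgroup
modulo $N$. Choose $K$ as in~(\ref{level}). A component of $S_\CC$ covers
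$S_\Gamma$. Let $Z_1$ be an irreducible component of the inverse image of $Z$ in
it. Then $\|Z_1\|\le\delta(Z)$, and $Z_1$ is generic by
Proposition~\ref{generic}.

Let $\ell<\ell'$ be the two smallest good primes that do not divide $N$. Since
the good primes have positive density, we have $\ell'=O((1+s)^2)$. Let $Q$,
$R_0$ and $R_1$ be the operators attached to $\ell$, and let $Q'$ be the
analogue of $Q$ for $\ell'$.

If $Z_1$ is not defined over $\QQbar$, choose $\tau\in\Aut(\CC/\QQbar)$ with
$\tau Z_1\ne Z_1$ and put $D=R_1(Z_1-\tau Z_1)$. This divisor is principal by
Proposition~\ref{kill}(c). If $Z_1$ is defined over $\QQbar$, put
$$
D=Q'\,Q\,R_1R_0\,Q\,Z_1.
$$
By Proposition~\ref{kill}(a), the divisor $R_1R_0QZ_1$ is torsion, and hence so
is $D$. In case~A we also apply Proposition~\ref{kill}(b), first at $\ell$ and
then at $\ell'$. It shows that the order of $QR_1R_0QZ_1$ is a power of $\ell$,
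and then that $D$ is principal.

In each of these situations, Propositions~\ref{generic} and~\ref{injective} show
that $D\ne0$. Proposition~\ref{gap} then gives
$$
c_1\le\|D\|\le(\ell')^{O(1)}\,\delta(Z).
$$
This is the first inequality of the theorem.

For the second it suffices to show that $s\le2\log_2I+\#\Sigma$. Let $U$ be the
closure of $\Gamma$ in $\prod_pH(\ZZ_p)$. It is open of index $I$. Let $U_p^-$
and $U_p^+$ be the projections to $H(\ZZ_p)$ of the groups
$$
U\cap\prod_{q\le p}H(\ZZ_q)\qquad\hbox{and}\qquad U\cap\prod_{q\ge p}H(\ZZ_q).
$$
The product over $p$ of the indices of the $U_p^-$ equals $I$, and the same
holds for the $U_p^+$. So both projections are onto for all but at most
$2\log_2I$ primes. For such a prime, the commutators of the two displayed groups
lie in the factor $H(\ZZ_p)$ and include all commutators of that factor. If
$p\notin\Sigma$, it follows that $U$ contains $H(\ZZ_p)$, and so $p\nmid N$. The
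proof of the theorem is complete.\hfill$\square$

\medskip

In the corollaries, $c$ and $\kappa$ again denote positive constants that do not
depend on the congruence subgroup or on the curve.

\begin{cor}\label{surfaces}
Suppose that $n=2$ and that $\Gamma$ is torsion free of index $I$. Let $Y$ be a
smooth connected complex curve, not necessarily complete, with Euler
characteristic $-e$. Let $Y\to S_\Gamma$ be a non-constant morphism whose image
is not totally geodesic. Then
$$
e\ge c\,I/(\log2I)^\kappa.
$$
Moreover, the closure of the image of $\pi_1(Y)$ in $\prod_pH(\ZZ_p)$ has index
at most $c^{-1}e\,(\log2e)^\kappa$.
\end{cor}

\noindent{\bf Proof.}\, The holomorphic sectional curvature of $\DD$ is bounded
above by a negative constant. By the Ahlfors--Schwarz lemma, $Y$ is hyperbolic
and $\int_Y\omega=O(e)$. The volume of $S_\Gamma$ is proportional to $I$, so the
theorem gives the first statement.

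By Proposition~\ref{generic}, the image of $\pi_1(Y)$ is Zariski dense in $H$.
By Nori's strong approximation theorem~\cite{NOR}, its closure is open. The
closure therefore defines a congruence subgroup $\Gamma'\subset\Gamma$, and the
morphism lifts to $S_{\Gamma'}$. Applying the first statement to $\Gamma'$
bounds its index.\hfill$\square$

\medskip

The second statement is a function field form of Serre's uniformity question.
Congruence covers of a fixed curve $Y$ show that the exponent of $e$ cannot be
lowered. When $S_\Gamma$ is compact, the first statement bounds the geometric
genus of its curves. A ball quotient defined by a division algebra of degree $3$
contains no totally geodesic curves~\cite{CS}. On its congruence covers,
{\it every} curve therefore has genus at least $c\,I/(\log2I)^\kappa$.

\begin{cor}\label{curves}
Let $X$ be the modular or Shimura curve attached to a congruence subgroup of
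index $I$ in the norm one group of a fixed quaternion order. Let
$Z\subset X\times X$ be an irreducible curve whose projections have degrees
$d_1,d_2\ge1$. If
$$
d_1+d_2<c\,I/(\log2I)^\kappa,
$$
then $Z$ is a Hecke correspondence.
\end{cor}

\noindent{\bf Proof.}\, We have $\delta(Z)=O((d_1+d_2)/I)$. By the theorem, $Z$
is totally geodesic. As it is not a fiber, it is the image of the graph of an
element of ${\rm PSL}_2(\RR)$. Since $Z$ is algebraic, this element
commensurates the Fuchsian group of $X$.\hfill$\square$

\medskip

For $d_1=d_2=1$ and $X=X_{ns}(p)$, this recovers the known fact that exotic
automorphisms occur for only finitely many primes $p$.

\begin{rem}
The congruence hypothesis cannot be dropped. Let $S_\Gamma$ be a compact ball
quotient that fibers over a curve of positive genus, such as the
Cartwright--Steger surface. The general fiber is not totally geodesic. \'Etale
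covers of the base give covers of $S_\Gamma$ of unbounded degree, and each of
them contains a copy of that fiber.
\end{rem}

\end{document}
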